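\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\va}{\mathbf{1}}
\newcommand{\z}{\bar z}
\newcommand{\h}{\bar h}
\newcommand{\uz}{\underline z}
\newcommand{\ub}{\underline\beta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bt}{\boxtimes}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
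\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Quasi-rational conformal field theories are current-current deformations of rational ones}
\par\bigskip
{\large Abstract}
\end{center}

We classify quasi-rational two-dimensional conformal field theories in terms of rational ones. Let $F$ be a compact unitary full vertex operator algebra with modular covariant torus one-point functions. Suppose that every irreducible module of its chiral algebra which occurs in $F$ is $C_1$-cofinite. We prove that $F$ is a current-current deformation, in the sense of Moriwaki, of a theory with finitely many primary fields. In particular, the central charges of $F$ are rational numbers, $F$ is a limit of rational theories, and $F$ is itself rational unless it has both chiral and anti-chiral abelian currents. The main tool is a Verlinde formula for theories with infinitely many sectors.

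\bigskip
\begin{center}{\large\bf Introduction}\end{center}

A two-dimensional conformal field theory is called \emph{rational} if it has finitely many primary fields with respect to its chiral and anti-chiral algebras. Moore and Seiberg \cite{MS} also considered \emph{quasi-rational} theories. These may have infinitely many primary fields, but only finitely many appear in each operator product. The basic example is a free boson on a circle of generic radius.

Moriwaki \cite{M1} constructed, for any theory with commuting currents, a family of \emph{current-current deformations} parametrized by an orthogonal Grassmannian. Applied to a rational theory, this generalizes the change of radius of the circle. It is natural to ask whether there are any other quasi-rational theories, for example one with irrational central charge, or an irrational one without currents.

In this paper we do two things:
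\begin{enumerate}
\item we prove a Verlinde formula for unitary quasi-rational theories;
\item we use it to show that every such theory is a current-current deformation of a rational one.
\end{enumerate}

\begin{center}{0.1. \bf Quasi-rational conformal field theory}\end{center}

By a \emph{conformal field theory} we mean a compact unitary full vertex operator algebra $F$ with $F_{0,0}=\C\va$, such that the torus one-point functions of its chiral and anti-chiral fields are modular covariant (see Section \ref{s:setting}). Let $V=\ker\bar D$ and $\bar V=\ker D$ be the chiral and anti-chiral algebras. A \emph{sector} of $F$ is an isomorphism class of irreducible $V$-modules occurring in $F$.

We call $F$ \emph{rational} if it is a finite direct sum of irreducible $V\otimes\bar V$-modules. We call $F$ \emph{quasi-rational} if every sector $M$ is $C_1$-cofinite, that is,
\[
\delta(M)=\dim M/\operatorname{span}\{v(-1)m\mid v\in V_n,\ n>0,\ m\in M\}<\infty .
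\]
This is Nahm's formulation of quasi-rationality \cite{N}. We impose no condition on the $\bar V$-modules, and we do not assume that $V$ or $F$ is finitely generated.

Conditions of this kind underlie much of the algebraic theory of irrational models. Huang \cite{H2} constructed the tensor category of $C_1$-cofinite modules. The consistency of all correlation functions \cite{M2}, and the Osterwalder--Schrader axioms \cite{AMT}, were proved for \emph{locally $C_1$-cofinite} full vertex operator algebras (the latter with additional growth conditions). That condition is close to ours; it is imposed on both sides, but over subalgebras of $V$ and $\bar V$. By \cite[Theorem A.2]{M2}, it holds for current-current deformations of strongly rational theories. Our result goes in the converse direction.

\begin{center}{0.2. \bf Main results}\end{center}

Let $H_l$ and $H_r$ be the real forms of the centers of the Lie algebras $F_{1,0}$ and $F_{0,1}$. Let $H=H_l\oplus H_r$, with the bilinear form which is positive on $H_l$ and negative on $H_r$, and let $p$ be the projection onto $H_l$. By \cite{M1},
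\[
F=\bigoplus_{\al\in\Lambda}M_{H,p}(\al)\otimes\Om^\al ,
\]
where $M_{H,p}(\al)$ is a Fock module, $\Om=\bigoplus\Om^\al$ is the vacuum space, and $\Lambda=\{\al\mid\Om^\al\ne0\}$. Let $P_>(H)$ be the Grassmannian of orthogonal projections onto maximal positive subspaces of $H$. Replacing $p$ by $p'\in P_>(H)$ gives the current-current deformation $F_{p'}$. Let $R\subset V$ and $\bar R\subset\bar V$ be the commutants of $H_l$ and $H_r$.

\begin{main}
Let $F$ be a quasi-rational conformal field theory.
\begin{enumerate}
\item $\Lambda$ is a lattice of full rank in $H$, on which the bilinear form takes rational values.
\item Each $\Om^\al$ is a finite direct sum of irreducible $R\otimes\bar R$-modules, and only finitely many isomorphism classes occur in $\Om$.
\item Every $F_{p'}$ is a conformal field theory. It is rational if and only if $p'$ preserves $\Lambda\otimes\Q$, and such $p'$ are dense in $P_>(H)$.
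\end{enumerate}
In particular, $F$ is a current-current deformation of a rational conformal field theory.
\end{main}

It follows that $c,\bar c\in\Q$, which extends the theorem of Anderson and Moore \cite{AM} from rational to quasi-rational theories. It also follows that $F$ is rational whenever $H_l=0$ or $H_r=0$ (Corollary \ref{c:final}). Thus an irrational theory without currents, or any theory with irrational central charge, must contain a sector which is not $C_1$-cofinite.

Here ``rational'' has its original meaning. We do not prove that the chiral algebra of a theory with finitely many primary fields is $C_2$-cofinite. For unitary vertex operator algebras, that property is equivalent to regularity \cite{DRXZ}.

\begin{center}{0.3. \bf Idea of the proof}\end{center}

Each sector $X$ defines a topological defect line, which acts on a sector $M$ by a normalized $S$-matrix entry $s(X,M)$. Our Verlinde formula says that the modular transform of the trace of this operator counts the states of a unitary module.

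The braiding of sectors is unitary, so their fusion rules are amenable by a theorem of Longo and Roberts \cite{LR}. Hence a positive proportion of the defects are close to the identity. Such a defect has states of small conformal weight. If the weights of these states did not come from currents, their derivatives would produce too many states of weight close to $(1,0)$ or $(0,1)$. This forces a defect close to the identity to lie in one of finitely many spectral flow orbits. A random walk argument then shows that there are only finitely many orbits altogether.

Several steps adapt known ideas. The unitary structure on tensor products is that of Gui \cite{G}. We obtain its positivity from a light-cone limit, a method familiar from the conformal bootstrap (see \cite{PQR}). Our proof of rigidity adapts the counting argument of Etingof and Penneys \cite{EP}; see McRae \cite{Mc} for general rigidity results for $C_1$-cofinite modules. The comparison of the two cycles of a torus two-point function is due to Moore and Seiberg \cite{MS}, and was made rigorous in the regular case by Huang \cite{H1}; for rational theories, the resulting defect partition functions appear in \cite{PZ}. The relation between continuous families of defects and currents is discussed in physics in \cite{DSZ}.

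\begin{center}{\bf Outline.}\end{center}

Section \ref{s:setting} fixes the setting. Section \ref{s:light} treats states of small weight and the charge lattice. In Section \ref{s:category} we show that the sectors form a unitary braided tensor category, and in Section \ref{s:verlinde} we prove the Verlinde formula. Section \ref{s:finite} proves the finiteness of the vacuum space, and Section \ref{s:deform} completes the proof of the Main Theorem.

\section{Unitary full vertex operator algebras}\label{s:setting}

In this section we state our assumptions precisely. We use the terminology of \cite{M1}.

\subsection{Unitarity and sectors}
Let $F$ be a compact full conformal vertex algebra of central charge $(c,\bar c)$ with $F_{0,0}=\C\va$. As in \cite{AMT}, products and iterates of two vertex operators converge absolutely in $|z_1|>|z_2|$ and $|z_2|>|z_1-z_2|$, respectively. In this paper $|z|$ is the usual absolute value.

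We assume that $F$ is \emph{unitary} \cite{AMT}. This means that it has an inner product, linear in the first variable and with $\ip{\va,\va}=1$, and an antilinear involutive automorphism $\phi$, such that $a^*=(-1)^{L(0)-\bar L(0)}\phi(a)$ satisfies
\begin{equation}\label{e:adj}
\ip{b,Y(a^*,\uz)b'}=\ip{Y(e^{zL(1)+\z\bar L(1)}z^{-2L(0)}\z^{-2\bar L(0)}a,\uz^{-1})b,b'} .
\end{equation}
By skew-symmetry, the condition that $\phi$ preserves vertex operators is equivalent to
\begin{equation}\label{e:star}
Y(b^*,\uz)a^*=e^{zD+\z\bar D}\,(Y(a,\uz)b)^* .
\end{equation}
In both identities the formal variables are treated as real.

Such an $F$ is simple and has non-negative weights, and $V=\bigoplus_nF_{n,0}$ and $\bar V=\bigoplus_nF_{0,n}$ \cite[Section 2.2]{AMT}. By simplicity, $F$ has no zero divisors: $Y(a,\uz)b\ne0$ for $a,b\neq0$ \cite[Section 3.1]{M1}.

A module is \emph{unitary} if it has an inner product satisfying \eqref{e:adj}. A vector of weight zero in a unitary module is killed by $L(-1)$. Hence every irreducible unitary $V$-module $M\not\cong V$ has lowest weight $h_M>0$. By compactness and unitarity,
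\[
F=\bigoplus_{M\in S}M\otimes F_M ,
\]
where $S$ is the countable set of sectors and $F_M$ is a unitary $\bar V$-module. We have $F_V=\bar V$, and $F_M$ has a vector of weight zero only if $M=V$.

\subsection{Charges and the vacuum space}
The Lie algebras $F_{1,0}$ and $F_{0,1}$ are reductive by unitarity. Let $H_l$ and $H_r$ be the $*$-fixed parts of their centers. Then $(F,H,p)$ is a positive full $\mathcal H$-vertex algebra. Set $\bar p=1-p$. We write $(-,-)_p$ for the positive definite form on $H$, and
\[
(\al,\ga)=(p\al,p\ga)_p-(\bar p\al,\bar p\ga)_p
\]
for the indefinite one.

By \cite[Section 5]{M1}, the subspace of charge $\al$ is $F^\al=M_{H,p}(\al)\otimes\Om^\al$, and $\Om$ is a generalized full vertex algebra. Let $L^\Om(n)$ and $\bar L^\Om(n)$ be the modes of $\omega-\omega_{H_l}$ and $\bar\omega-\omega_{H_r}$. The eigenvalues $t,\bar t\ge0$ of $L^\Om(0),\bar L^\Om(0)$ are called \emph{neutral weights}. They give the grading $\Om^\al=\bigoplus\Om^\al_{t,\bar t}$. Set
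\[
\Om^\al_{\bullet,0}=\bigoplus_t\Om^\al_{t,0},\qquad R=\Om^0_{\bullet,0},\qquad \bar R=\bigoplus_{\bar t}\Om^0_{0,\bar t},\qquad A=M_{H,p}\otimes R\otimes\bar R .
\]
The algebra $A$ is the part of charge zero of $V\otimes\bar V$. Since $H$ is central, $A$ contains $F_{1,0}$ and $F_{0,1}$, and $R_1$ is the semisimple part of $F_{1,0}$. Finally, set
\[
L=\{\al\in H\mid\Om^\al_{0,0}\ne0\}\subset\Lambda .
\]

\begin{lem}\label{l:L}
$L$ and $\Lambda$ are subgroups of $H$. The group $L$ is discrete and even, and $(L,\Lambda)\subset\Z$. For $\al\in L$, multiplication by a non-zero vector $e_\al\in\Om^\al_{0,0}$ is an isomorphism $\Om^\ga\to\Om^{\ga+\al}$ of $R\otimes\bar R$-modules.
\end{lem}
\begin{proof}
The map $*$ sends $\Om^\al_{t,\bar t}$ to $\Om^{-\al}_{t,\bar t}$. A vector of $\Om^\al_{0,0}$ is killed by $L^\Om(-1)$ and $\bar L^\Om(-1)$, so its vertex operator on $\Om$ is constant. Since there are no zero divisors, $L$ and $\Lambda$ are groups and $e_{-\al}e_\al\in\C^\times\va$. This gives the isomorphism. Integrality and evenness follow from the axioms (GFV1) and (GFV2) of \cite{M1}. The total weight of $e_\al$ in $F$ is $(\al,\al)_p/2$, so $L$ is discrete by compactness.
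\end{proof}

\subsection{Modular covariance}
Let $V=\bigoplus V_{[k]}$ be the grading for Zhu's vertex operator $Y[v,z]=Y(e^{zL(0)}v,e^z-1)$, and let $o(v)$ be the zero mode of $v$ \cite{Z,DLM}. For $v\in V_{[k]}\otimes\bar V_{[l]}$ and $q=e^{2\pi i\tau}$, set
\[
Z(v;\tau)=\sum_{\al,h,\h}\Tr_{F^\al_{h,\h}}\bigl(o(v)\bigr)\,q^{h-c/24}\bar q^{\h-\bar c/24},
\]
where each trace is that of the diagonal block. We call $F$ a \emph{conformal field theory} if all these series converge absolutely and
\begin{equation}\label{e:mod}
Z(v;-1/\tau)=\tau^k\bar\tau^{\,l}Z(v;\tau).
\end{equation}
This is a part of the usual genus-one axiom (compare \cite{HK}). From now on $F$ is a conformal field theory.

By analytic continuation, \eqref{e:mod} holds with $\tau$ and $\bar\tau$ independent. We often take $q=e^{-\be}$ and $\bar q=e^{-\bar\be}$ with independent $\be,\bar\be>0$. We then write $\ub=(\be,\bar\be)$, and $\ub'=(\be',\bar\be')=(4\pi^2/\be,4\pi^2/\bar\be)$ for its modular transform. For a bigraded space $T$, set
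\[
\chi_T(\ub)=\sum_{h,\h}\dim T_{h,\h}\,e^{-\be(h-c/24)-\bar\be(\h-\bar c/24)} .
\]

For $\la\in H\otimes\C$, consider the generating series $u_\la=e^{(p\la)[-1]}\va\otimes e^{(\bar p\la)[-1]}\va$. By Zhu's recursion, inserting $o(u_\la)$ multiplies the character of $M_{H,p}(\al)$ by
\begin{equation}\label{e:fock}
\exp\Bigl((\la,\al)_p+\tfrac12(p\la,p\la)_pE_2(\tau)+\tfrac12(\bar p\la,\bar p\la)_p\overline{E_2(\tau)}\Bigr).
\end{equation}
Here $E_2=-\frac1{12}+2\sum_n\sigma_1(n)q^n$, which satisfies $E_2(-1/\tau)=\tau^2E_2(\tau)-\tau/2\pi i$.

\section{Light states and the charge lattice}\label{s:light}

In this section we study modules whose characters are close to that of $F$. Quasi-rationality is not needed here.

\begin{lem}\label{l:light}
Let $T_n$ be unitary $A$-modules with compact spectrum, and let $\kappa_n>0$. Suppose that $\kappa_n\chi_{T_n}(\ub)\to\chi_F(\ub)$ for all $\ub$. Then, for large $n$, $T_n$ has a non-zero vector with neutral weights $(0,0)$ and conformal weights $h,\h<1$.
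\end{lem}
\begin{proof}
By the continuity theorem for Laplace transforms, the measures $\kappa_n\sum\dim(T_n)_{h,\h}\,\delta_{(h,\h)}$ converge vaguely to the corresponding measure of $F$. Choose $0<\ep<1$ so that the closed squares of side $2\ep$ centered at $(0,0)$, $(1,0)$ and $(0,1)$ meet the spectrum of $F$ at most in their centers. Let $E_n\subset T_n$ be the subspace with $h,\h<\ep$. Then $\kappa_n\dim E_n\to1$.

All positive modes kill $E_n$. If $J$ is a coroot of $R_1$, then $J(0)$ has integral eigenvalues, and $L(0)\ge J(0)^2/2\ip{J,J}$ by the Sugawara construction. After decreasing $\ep$, we may therefore assume that the zero modes of $R_1$ and $\bar R_1$ vanish on $E_n$. The commutation relations now give, for $J,J'\in F_{1,0}$ and $m,m'\in E_n$,
\begin{align*}
\ip{J(-1)m,J'(-1)m'}&=\ip{J,J'}\ip{m,m'},\\
\ip{L^\Om(-1)m,J(-1)m'}&=0,\\
\ip{L^\Om(-1)m,L^\Om(-1)m'}&=2\ip{L^\Om(0)m,m'} .
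\end{align*}
Hence the subspace of $T_n$ with weights in $[1,1+\ep]\times[0,\ep]$ has dimension at least
\[
\dim F_{1,0}\cdot\dim E_n+\dim L^\Om(0)E_n .
\]
Its dimension multiplied by $\kappa_n$ has upper limit at most $\dim F_{1,0}$. Thus $\kappa_n\dim L^\Om(0)E_n\to0$, and similarly $\kappa_n\dim\bar L^\Om(0)E_n\to0$. So $L^\Om(0)$ and $\bar L^\Om(0)$ have a non-zero common kernel in $E_n$ for large $n$.
\end{proof}

The next statement is a form of charge quantization. For regular vertex operator algebras, compare \cite{DM}.

\begin{prop}\label{p:lattice}
$L$ spans $H$. Hence $L\subset\Lambda\subset L^\vee$ are lattices of full rank.
\end{prop}
\begin{proof}
For $\la\in H$, consider the unitary $A$-module $T_\la=\bigoplus_\al M_{H,p}(\al+\la)\otimes\Om^\al$. Apply \eqref{e:mod} to the homogeneous components of $u_{2\pi i(p-\bar p)\la}$ and sum them using \eqref{e:fock}. The sums converge absolutely, because $(\al,\al)_p\le2(h+\h)$ on $F^\al_{h,\h}$. We obtain
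\[
\chi_{T_\la}(\ub)=\sum_{\al\in\Lambda}e^{2\pi i(\la,\al)}\chi_{F^\al}(\ub').
\]
If $e^{2\pi i(\la_n,\al)}\to1$ for all $\al\in\Lambda$, then $\chi_{T_{\la_n}}\to\chi_F$ by dominated convergence. For large $n$, Lemma \ref{l:light} then gives an element of $L$ at Euclidean distance less than $2$ from $-\la_n$.

Since $\Lambda$ is countable, it follows that there are $\al_1,\dots,\al_k\in\Lambda$ and $\ep>0$ such that the set
\[
\{\la\in H\mid |e^{2\pi i(\la,\al_j)}-1|<\ep\text{ for }j=1,\dots,k\}
\]
lies within distance $2$ of $L$. A set of this form (a Bohr set) is relatively dense in $H$. Hence $L$ spans $H$, and the rest follows from Lemma \ref{l:L}.
\end{proof}

\section{The tensor category of sectors}\label{s:category}

From now on $F$ is quasi-rational. In this section we show that the finite direct sums of sectors form a rigid $C^*$-tensor category with a unitary braiding.

\subsection{$C_1$-cofinite modules and conjugation}
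We use the following results of Huang.

\begin{thm}[\cite{H2}]\label{t:huang}
The $C_1$-cofinite grading-restricted generalized $V$-modules form a vertex tensor category. In particular, they form a braided monoidal category with twist $e^{2\pi iL(0)}$. If $N$ is spanned by the coefficients of an intertwining operator of type $\binom N{X\,M}$ with $X,M$ in this category, then $\delta(N)\le\delta(X)\delta(M)$.
\end{thm}

We recall what this structure provides. Morphisms $X\bt M\to N$ correspond to intertwining operators of type $\binom N{X\,M}$. The universal operator $\cY_{X,M}$ is surjective, so $\bt$ preserves surjections. Products and iterates of intertwining operators converge absolutely in their domains, and extend to multivalued holomorphic functions on $\{z_1z_2(z_1-z_2)\ne0\}$. The associator identifies them on $z_1>z_2>0$. We suppress associators and write $\sigma$ for the braiding. Note that a semisimple quotient of $N$ has length at most $\delta(N)$.

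The \emph{conjugate} $M^*$ of a module $M$ is the conjugate vector space, with the action $Y(v^*,-z)m^*=(Y(v,z)m)^*$. If $M\subset F$, then $M^*$ is its image under $*$. Hence $S$ is closed under conjugation. An intertwining operator $\cY$ of type $\binom N{X\,M}$ gives one of type $\binom{N^*}{M^*\,X^*}$ by
\[
\cY^*(m^*,z)x^*=e^{zL(-1)}(\cY(x,z)m)^*\qquad(z>0).
\]
This identifies $(X\bt M)^*$ with $M^*\bt X^*$. Conjugation turns a product at $(z_1,z_2)$ into an iterate at $(z_1,z_1-z_2)$, and this substitution preserves the region $z_1>z_2>0$. So conjugation is compatible with the associators. It replaces $e^{\pi i}z$ by $e^{-\pi i}z$, and therefore
\begin{equation}\label{e:braidconj}
(\sigma_{X,M})^*=\sigma_{X^*,M^*}^{-1}.
\end{equation}

If $M$ and $N$ are unitary, the chiral version of \eqref{e:adj},
\[
\ip{m,\cY^\dagger(x^*,z)n}=\ip{\cY(e^{zL(1)}z^{-2L(0)}x,z^{-1})m,n},
\]
defines an intertwining operator $\cY^\dagger$ of type $\binom M{X^*\,N}$. This is the usual adjoint operator \cite{FHL,G}, with the factor $e^{\pi iL(0)}$ absorbed into $*$.

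For unitary $X$, let $\cE_X$ be the adjoint of the creation operator of type $\binom X{X\,V}$, and let $e_X:X^*\bt X\to V$ be the corresponding morphism. It is characterized by
\[
\ip{\cE_X(x_2^*,z)x_1,\va}=\ip{x_1,x_2}z^{-2h}
\]
for quasi-primary vectors $x_1,x_2$, where $h$ is the weight of $x_2$. Thus $e_X$ determines the inner product, and $(e_X)^*=e_X$. The Hilbert space adjoint $f^\dagger$ of a morphism $f:X\to M$ is characterized by $e_M(f^*\bt1)=e_X(1\bt f^\dagger)$.

\subsection{Positivity from a light-cone limit}
Realize $X,M\in S$ inside $F$ as $X\otimes\xi$ and $M\otimes\eta$, where $\xi\in F_X$ and $\eta\in F_M$ are quasi-primary unit vectors.

\begin{lem}\label{l:cone}
There are a unitary module $U$ of finite length and a surjective intertwining operator $\cY$ of type $\binom U{X\,M}$ such that
\begin{equation}\label{e:vac}
Y_M(\cE_X(x_2^*,z_1-z_2)x_1,z_2)=\cY^\dagger(x_2^*,z_1)\cY(x_1,z_2).
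\end{equation}
Each irreducible summand of $U$ occurs in the span of the coefficients of $Y(x,\uz)m$, for $x\in X\otimes\xi$ and $m\in M\otimes\eta$.
\end{lem}
\begin{proof}
Let $Q$ be the largest semisimple quotient of $X\bt M$ whose summands occur in this span. It has finite length. Fix a unitary structure on $Q$, and let $\cY_Q$ be the associated intertwining operator.

The coefficient of $\z^r$ in $Y(x,\uz)m$ is an intertwining operator of $V$-modules. So it equals $f_r\cY_Q(x,z)m$ for a $V$-homomorphism $f_r:Q\to F$. Let $K_r=f_r^\dagger f_r$, a positive element of the finite-dimensional algebra $\End_V(Q)$. By \eqref{e:adj},
\begin{equation}\label{e:four}
\ip{Y(x_2^*,1,1)Y(x_1,z,\z)m_1,m_2}=\sum_r\z^{\,r}\ip{\cY_Q^\dagger(x_2^*,1)K_r\cY_Q(x_1,z)m_1,m_2}.
\end{equation}
If $x_1=x_2$ is quasi-primary and $m_1=m_2$ is homogeneous, then all coefficients of this series are non-negative. Since $\cY_Q$ is surjective, $K(\z)=\sum_rK_r\z^{\,r}$ therefore converges for $0<\z<1$.

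Now regard $z$ and $\z$ as independent variables in $\{\zeta\mid |\zeta|<1,\ \re\zeta>1/2\}$. Then \eqref{e:four} equals
\[
\ip{Y(Y(x_2^*,1-z,1-\z)x_1,z,\z)m_1,m_2},
\]
because both are holomorphic and they agree when $\z$ is the conjugate of $z$.

Let $\h$ be the weight of $\xi$. By \eqref{e:adj}, the component of $Y(x_2^*,z_0,\z_0)x_1$ in $V$ is $\z_0^{-2\h}\cE_X(x_2^*,z_0)x_1$. All other components have positive anti-chiral weight, so they carry higher powers of $\z_0$. Thus, for fixed $1/2<z<1$, the product of \eqref{e:four} with $(1-\z)^{2\h}$ tends to
\[
\ip{Y_M(\cE_X(x_2^*,1-z)x_1,z)m_1,m_2}
\]
as $\z\uparrow1$.

The functionals $K\mapsto\ip{\cY_Q^\dagger(x_2^*,1)K\cY_Q(x_1,z)m_1,m_2}$ separate the points of $\End_V(Q)$. Hence $(1-\z)^{2\h}K(\z)$ converges to some $K\ge0$. Take $U=K^{1/2}Q$ and $\cY=K^{1/2}\cY_Q$.
\end{proof}

Let $\rho:X\bt M\to U$ be the surjection given by $\cY$. By \eqref{e:vac}, the morphism $e_X\bt1_M$ factors through $1_{X^*}\bt\rho$.

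\subsection{Rigidity and unitarity}

\begin{prop}\label{p:rigid}
The map $\rho$ is an isomorphism. The module $X$ is rigid, with dual $X^*$ and evaluation $e=e_X$.
\end{prop}
\begin{proof}
Apply Lemma \ref{l:cone} with $M=X^*$ and take conjugates. We obtain a semisimple quotient $\rho':X\bt X^*\to U'$ and a morphism $g:U'\bt X\to X$ with
\[
1_X\bt e=g(\rho'\bt1_X).
\]
Decompose $U'$ into irreducible summands, and discard those on which $g$ vanishes. We claim that $V$ is one of the remaining summands.

Suppose it is not. Write $\sigma=\sigma_{X^*,X}$. Then $(e,\rho'\sigma):X^*\bt X\to V\oplus U'$ is surjective. For $1\le j\le n$, define
\[
\ep^n_j=(1_{X^{\bt(j-1)}}\bt e\bt1)(\sigma_{X^*,X^{\bt(j-1)}}\bt1):\ X^*\bt X^{\bt n}\to X^{\bt(n-1)} .
\]
We show by induction on $n$ that, for any object $B$ and morphisms $f_j:B\bt X^{\bt(n-1)}\to V$,
\begin{equation}\label{e:indep}
\sum_jf_j(1_B\bt\ep_j^n)=0\quad\Longrightarrow\quad f_1=\dots=f_n=0 .
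\end{equation}
By naturality of the braiding, $\ep^{n-1}_{j-1}=(e\bt1)(1_{X^*}\bt b_j)$ for an automorphism $b_j$ of $X^{\bt(n-1)}$. So for $j\ge2$,
\[
\ep^n_j=(1_X\bt\ep^{n-1}_{j-1})(\sigma\bt1)=(g\bt1)(\rho'\sigma\bt b_j),
\]
whereas $\ep^n_1=e\bt1$. The surjectivity of $(e,\rho'\sigma)$ gives $f_1=0$. The remaining relation is the case $n-1$ with $B\bt X$ in place of $B$. This proves \eqref{e:indep}.

It follows that $\dim\Hom((X^*)^{\bt n}\bt X^{\bt n},V)\ge n!$. By Theorem \ref{t:huang} this dimension is at most $\delta(X)^{2n}$. This contradiction proves the claim.

Rescale the embedding $V\subset U'$ so that $g$ restricts to the unit isomorphism $V\bt X\to X$. Regard $1_X\bt e\bt1_M$ as an intertwining operator $\Phi$ with inputs $X\bt X^*$ and $X\bt M$. If $\rho'(w)=\va$, then $\Phi(w,z)$ is the identity of $X\bt M$. But $\Phi(w,z)$ kills $\ker\rho$, because $e\bt1_M$ factors through $1\bt\rho$. Hence $\ker\rho=0$.

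In particular $X\bt X^*$ is semisimple, so the embedding $V\subset U'$ lifts to $\iota:V\to X\bt X^*$. Then $(1\bt e)(\iota\bt1)=1_X$. The scalar $a=(e\bt1)(1\bt\iota)\in\End(X^*)$ satisfies $e(a\bt1)=e$, so $a=1$.
\end{proof}

Let $\cS$ be the category of unitary $V$-modules which are finite direct sums of sectors.

\begin{thm}\label{t:category}
$\cS$ is a rigid $C^*$-tensor category with a unitary braiding. For $X,M\in\cS$, the identity \eqref{e:vac} holds with $\cY=\cY_{X,M}$. Equivalently, $\cY_{X,M}^\dagger$ is the intertwining operator of $e_X\bt1_M$.
\end{thm}
\begin{proof}
For irreducible $X$ and $M$, give $X\bt M$ the inner product of $U$. We claim that
\begin{equation}\label{e:nested}
e_{X\bt M}=e_M(1_{M^*}\bt e_X\bt1_M).
\end{equation}
Both sides are morphisms $M^*\bt X^*\bt U\to V$. Such a morphism is determined by its vacuum coefficients on quasi-primary vectors $m^*,x^*,u$ placed at $z_1$, $z_2$ and $0$, where $z_1>z_2>0$. By M\"obius covariance, each of these is a constant times
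\[
(z_1-z_2)^{h_u-h_m-h_x}z_1^{h_x-h_m-h_u}z_2^{h_m-h_x-h_u},
\]
where $h_m,h_x,h_u$ are the weights of the vectors. For the right and left sides of \eqref{e:nested}, respectively, these functions are
\[
\ip{\cE_M(m^*,z_1)\cY^\dagger(x^*,z_2)u,\va},\qquad \ip{\cE_U(\cY^*(m^*,z_1-z_2)x^*,z_2)u,\va}.
\]
Let $z_1\to\infty$ in the first and $z_1\to z_2$ in the second. Both constants are then seen to be $\ip{u,\cY(x,1)m}$. This proves \eqref{e:nested}.

By orthogonal decomposition, \eqref{e:nested} defines an inner product on $X\bt M$ for all $X,M\in\cS$, and \eqref{e:vac} continues to hold. From \eqref{e:nested} and coherence, we have $(f\bt f')^\dagger=f^\dagger\bt f'^\dagger$, and the associators and unit isomorphisms are unitary. Naturality of the braiding gives
\[
e_{M\bt X}(1\bt\sigma_{X,M})=e_{X\bt M}(\sigma_{X^*,M^*}\bt1).
\]
Together with \eqref{e:braidconj}, this says that $\sigma_{X,M}$ is unitary. Rigidity follows from Proposition \ref{p:rigid}.
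\end{proof}

\begin{cor}\label{c:irr}
Each $F_M$ is an irreducible $\bar V$-module.
\end{cor}
\begin{proof}
Let $W,W'\subset F_M$ be irreducible submodules with lowest weight unit vectors $\xi,\xi'$. Apply Lemma \ref{l:cone} to $(M\otimes\xi)^*$ and $M\otimes\xi'$. Since $V$ is a summand of $U=M^*\bt M$, there are $a\in M\otimes W$, $b\in M\otimes W'$ and $v\in V\otimes\bar V$ with $\ip{v,Y(a^*,\uz)b}\ne0$. By \eqref{e:adj} and skew-symmetry, $b$ is not orthogonal to $M\otimes W$. So $F_M$ has no two orthogonal irreducible submodules.
\end{proof}

Let $d_X\ge1$ be the dimension of $X$ in $\cS$. For $X\in S$ and $B\in\End(X\bt N)$, the normalized partial trace is
\[
\tr_X(B)=(e_Xe_X^\dagger)^{-1}(e_X\bt1)(1\bt B)(e_X^\dagger\bt1)\in\End(N).
\]
It is positive and faithful. For $X,M\in S$, the double braiding of $X\bt M$ is $\mathsf m=e^{2\pi i(L(0)-h_X-h_M)}$. Set $s(X,M)=\tr_X(\mathsf m)\in\C$. As in any unitary braided category, $s$ is symmetric, $|s|\le1$, $s(X,V)=1$, $s(X^*,M)=\overline{s(X,M)}$, and
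\begin{equation}\label{e:char}
s(X,M)s(X',M)=\sum_{N\in S}p_{XX'}^N\,s(N,M),\qquad p_{XX'}^N=\frac{d_N\dim\Hom(N,X\bt X')}{d_Xd_{X'}} .
\end{equation}

\section{A Verlinde formula for infinitely many sectors}\label{s:verlinde}

In this section we compute the modular transform of the partition function weighted by $s(X,-)$. The main difficulty is to continue an infinite sum of conformal blocks analytically. We show that positivity bounds each block in terms of a fixed number of its Taylor coefficients.

\subsection{Two estimates}
Fix $h\ge0$ and an integer $K>2h$. In this subsection $C$ denotes constants which depend only on $h$ and $K$.

\begin{lem}\label{l:max}
Let $f$ be holomorphic near a closed disc of radius $r$ centered on the imaginary axis. Suppose that $|f(u)|\le b\,|\re u|^{-2h}$ on its boundary. Then $|f|\le Cb\,r^{-2h}$ on the concentric disc of radius $r/2$.
\end{lem}
\begin{proof}
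We may assume that the center is $0$. The modulus of $(1+u^2/r^2)^K$ is $(2|\re u|/r)^K$ on the boundary, and at least $(3/4)^K$ on the smaller disc. Apply the maximum principle to its product with $f$.
\end{proof}

\begin{lem}\label{l:growth}
Let $E\ge0$, and let $f(u)=\sum a_ku^k$ be holomorphic in $|\im u|<2\pi$. Suppose that there are positive measures $\nu_\pm$ on $[-E,\infty)$ such that
\[
f(\pm u)=u^{2h}\int e^{-u\la}\,d\nu_\pm(\la)\qquad(\re u>0).
\]
Set $\|f\|=(1+E)^{2h}\sum_{k<K}|a_k|$. Then, for $\re u\ne0$,
\[
|f(u)|\le C\|f\|\,|u|^{2h}\bigl(1+|\re u|^{-2h}\bigr)e^{E|\re u|} .
\]
\end{lem}
\begin{proof}
Let $m(t)=\max_{|u|\le t}|f(u)|$ and $y=|\re u|$. Each integral is bounded in modulus by its value at $y$, and this value multiplied by $e^{-Ey}$ is non-increasing in $y$. Hence, for $0<t\le1$,
\begin{equation}\label{e:apriori}
|f(u)|\le m(t)\,|u|^{2h}\max(y^{-2h},t^{-2h})\,e^{Ey} .
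\end{equation}
Take $r=1/(1+E)$ and $t=\ep r$ with $\ep\le1/2$. Applying \eqref{e:apriori} on the circle $|u|=2r$, and then Lemma \ref{l:max}, we get $m(r)\le C\ep^{-2h}m(t)$. By Cauchy's estimates,
\[
m(t)\le\sum_{k<K}|a_k|+2\ep^Km(r)\le\sum_{k<K}|a_k|+2C\ep^{K-2h}m(t).
\]
Fix $\ep$ with $2C\ep^{K-2h}\le1/2$. Then $m(t)\le2\sum_{k<K}|a_k|$, and \eqref{e:apriori} gives the assertion.
\end{proof}

\subsection{Two-point blocks on the cylinder}
Fix $X\in S$, set $h=h_X$, and let $x\in X$ be a unit vector of lowest weight. Let $N\in\cS$, $B\in\End(X\bt N)$ and $\cY=\cY_{X,N}$. For $n\in N$ of weight $E$, let $n_\la$ be the component of weight $E+\la$ of $\cY(x,1)n$. For $\re u>0$, set
\begin{equation}\label{e:g}
g_x(B,n;u)=e^{uh}\ip{\cY^\dagger(x^*,e^u)B\,\cY(x,1)n,n}=\sum_{\la\ge-E}\ip{Bn_\la,n_\la}e^{-u\la}.
\end{equation}
This function continues analytically along every path avoiding $2\pi i\Z$.

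\begin{lem}\label{l:block}
\begin{enumerate}
\item $u^{2h}g_x(B,n;u)\to\ip{\tr_X(B)n,n}$ as $u\to0$ with $|\arg u|\le\pi/2$.
\item The function $f_x(n;u)=u^{2h}g_x(1,n;u)$ is holomorphic in $|\im u|<2\pi$. There are $v_k\in V_{[k]}$, independent of $N$ and $n$, such that $f_x(n;u)=\sum_{k\ge0}\ip{o(v_k)n,n}u^k$ near $0$.
\item $f_x(n;-u)=f_{x^*}(n;u)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The product in \eqref{e:g} represents the morphism $(e_X\bt1)(1\bt B)$. Write it as an iterate through $X^*\bt X$. This module is the sum of one copy of $V$ and of modules with positive weights. The projection onto $V$ is $(e_Xe_X^\dagger)^{-1}e_X^\dagger e_X$. Only the vacuum vector contributes at order $u^{-2h}$, and it gives the stated limit.

(2) By \eqref{e:vac},
\[
g_x(1,n;u)=\ip{o\bigl(\cE_X(e^{uL(0)}x^*,e^u-1)x\bigr)n,n}.
\]
The argument of $o$ is the operator product of $x^*$ and $x$ in Zhu's coordinate. Both vectors are primary of weight $h$, so it has the form $\sum_kv_ku^{k-2h}$ with $v_k\in V_{[k]}$. Hence $f_x$ is holomorphic at $0$, and so on the whole strip.

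(3) Near $u=0$, with $z_1/z_2=e^u$, we have
\[
f_x(n;u)=\Bigl(\frac u{2\sinh(u/2)}\Bigr)^{2h}(z_1-z_2)^{2h}\ip{Y_N(\cE_X(x^*,z_1-z_2)x,z_2)n,n}.
\]
The space $\Hom(X\bt X^*,V)$ is one-dimensional. So by skew-symmetry, exchanging $(x^*,z_1)$ with $(x,z_2)$ changes this expression only by a constant factor. The factor is $1$, since both expressions equal $\ip{n,n}$ at $u=0$.
\end{proof}

\subsection{The formula}
For $X\in S$, consider the unitary $V\otimes\bar V$-module
\[
T_X=\bigoplus_{M\in S}(X\bt M)\otimes F_M .
\]

\begin{thm}\label{t:verlinde}
$T_X$ has compact spectrum, and there is a constant $\kappa_X>0$ such that
\[
\kappa_X\,\chi_{T_X}(\ub)=\sum_{M\in S}s(X,M)\,\chi_{M\otimes F_M}(\ub')\qquad\text{for all }\ub .
\]
\end{thm}
\begin{proof}
\emph{Step 1: the two-point function on the torus.} Choose homogeneous orthonormal bases of all $M$ and $F_M$. Let $f_{E,\bar E}(u)$ be the sum of $f_x(m;u)$ over the basis vectors $m\otimes\xi$ of $F_{E,\bar E}$. By \eqref{e:g} and Lemma \ref{l:block}, this function satisfies the hypotheses of Lemma \ref{l:growth}, with $a_k=\Tr_{F_{E,\bar E}}o(v_k)$. The absolute convergence of the one-point functions gives
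\begin{equation}\label{e:summable}
\sum_{E,\bar E}\|f_{E,\bar E}\|\,e^{-\be E-\bar\be\bar E}<\infty\qquad\text{for all }\ub .
\end{equation}
Consider the series
\[
\Psi(u;\ub)=\sum_{E,\bar E}f_{E,\bar E}(u)\,e^{-\be(E-c/24)-\bar\be(\bar E-\bar c/24)}
\]
on the rectangle $\Pi_\be=\{|\re u|<\be,\ |\im u|<2\pi\}$. It converges locally uniformly: off the imaginary axis by Lemma \ref{l:growth}, and then near the axis by Lemma \ref{l:max}. Its Taylor coefficients are $Z(v_k;\ub)$.

The map $u\mapsto u'=-2\pi iu/\be$ sends $\Pi_\be$ onto $\Pi_{\be'}$. By \eqref{e:mod}, $Z(v_k;\ub')=(i\be/2\pi)^kZ(v_k;\ub)$. Therefore
\begin{equation}\label{e:cross}
\Psi(u;\ub)=\Psi(u';\ub')\qquad(u\in\Pi_\be).
\end{equation}
Put $u=\be-w$ with $w>0$ small. Then $u'=-2\pi i+w'$, where $w'=2\pi iw/\be$. We multiply \eqref{e:cross} by $(w/u)^{2h}=|w'/u'|^{2h}$ and let $w\downarrow0$.

\emph{Step 2: the right side.} For $m\in M$, \eqref{e:g} gives $g_x(1,m;u')=e^{2\pi ih}g_x(\mathsf m,m;w')$. Since $\arg u'=-\pi/2$ and $\arg w'=\pi/2$, Lemma \ref{l:block}(1) gives
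\[
|w'/u'|^{2h}f_x(m;u')=w'^{\,2h}g_x(\mathsf m,m;w')\longrightarrow s(X,M)
\]
for each basis vector $m$. Apply Lemma \ref{l:growth} on the circle of radius $|w'|/2$ about $u'$, and then Lemma \ref{l:max}. For small $w$ we obtain
\[
|w'|^{2h}|f_{E,\bar E}(u')|\le C\|f_{E,\bar E}\|\,e^{E|w'|/2}.
\]
By \eqref{e:summable} and dominated convergence, the right side tends to $\sum_Ms(X,M)\chi_{M\otimes F_M}(\ub')$.

\emph{Step 3: the left side.} After inserting \eqref{e:g}, all terms are non-negative. So we may sum first over $m\in M$, keeping a basis vector $n\in X\bt M$ fixed. By Theorem \ref{t:category}, the adjoint matrix of $\cY_{X,M}(x,1)$ is $(e_X\bt1_M)\,\cY_{X^*,X\bt M}(x^*,1)$. Hence
\begin{equation}\label{e:left}
(w/u)^{2h}\Psi(u;\ub)=\sum_{n\otimes\xi}k_n(w)\,e^{-\be(h_n-c/24)-\bar\be(\h_\xi-\bar c/24)},
\end{equation}
where $n\otimes\xi$ runs over an orthonormal basis of $T_X$, with weights $(h_n,\h_\xi)$, and
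\[
k_n(w)=w^{2h}g_{x^*}(e_X^\dagger e_X\bt1_M,\,n;\,w)\ge0 .
\]
The numbers $k_n(w)$ do not depend on $\ub$. By Lemma \ref{l:block}(1), each of them tends to the scalar $\kappa_X=\tr_{X^*}(e_X^\dagger e_X)>0$.

By Step 2, the sum \eqref{e:left} stays bounded as $w\downarrow0$, for every $\ub$. Fatou's lemma gives $\chi_{T_X}(\ub)<\infty$, so $T_X$ has compact spectrum. Comparing with the sum for $\ub/2$, we see that the terms with $h_n+\h_\xi>r$ contribute $O(e^{-r\min(\be,\bar\be)/2})$, uniformly for small $w$. Only finitely many other terms remain. Hence \eqref{e:left} tends to $\kappa_X\chi_{T_X}(\ub)$.
\end{proof}

\begin{cor}\label{c:nondeg}
If $s(X,M)=1$ for all $M\in S$, then $X=V$.
\end{cor}
\begin{proof}
In this case $\kappa_X\chi_{T_X}=\chi_F$, so $T_X$ has a vector of weight $(0,0)$. Its anti-chiral weight forces it to lie in the summand $X\otimes\bar V$. Hence $h_X=0$.
\end{proof}

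\section{Finiteness of the vacuum space}\label{s:finite}

In this section we show that there are finitely many sectors up to spectral flow.

\subsection{Spectral flow}
For $\la\in H_l$ and a $V$-module $M$, let $M^{(\la)}$ be its spectral flow, defined by Li's $\Delta$-operator \cite{Li}. It has the same action of $R$, and its charges are shifted by $\la$. In general it is a twisted module. Let $P\subset S$ be the set of sectors containing a non-zero vector killed by $L^\Om(0)$.

\begin{lem}\label{l:flow}
Every $N\in P$ is isomorphic to $V^{(\la)}$, where $\la$ may be taken to be the charge of any vector of $N$ killed by $L^\Om(0)$. We have $N\bt M\cong M^{(\la)}$ for $M\in S$. Thus $P$ is a group acting on $S$.
\end{lem}
\begin{proof}
Take such a vector $m$ of charge $\la$ which is killed by the positive modes of $H_l$. In $N^{(-\la)}$ it is killed by $L(-1)$, so
\[
\tfrac d{dz}Y(v,z)m=L(-1)Y(v,z)m .
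\]
For non-zero $v\in V$ of definite charge, this series is non-zero because $V$ is simple. The equation forces its lowest exponent to be $0$. So $N^{(-\la)}$ is untwisted and has a vacuum-like vector, and hence is isomorphic to $V$. Spectral flow preserves spaces of intertwining operators \cite{Li}, which gives $V^{(\la)}\bt M\cong M^{(\la)}$. It follows that $P$ is closed under $\bt$, and that $N^*\in P$ is inverse to $N$.
\end{proof}

Let $P'$ be the set of $M\in S$ such that $F_M$ has a non-zero vector killed by $\bar L^\Om(0)$.

\begin{lem}\label{l:Pprime}
$P'$ is contained in finitely many $P$-orbits.
\end{lem}
\begin{proof}
We first show that a non-zero space $\Om^\ga_{\bullet,0}$ is an irreducible $R$-module. Let $W,W'$ be irreducible submodules, and take non-zero $a\in W$ and $b\in W'$. The kernel of $\bar L^\Om(-1)$ is a subalgebra of $\Om$. So the non-zero series $Y(a^*,\uz)b$ has its coefficients in $M_{H,p}\otimes R$. By \eqref{e:adj} and skew-symmetry, $b$ is not orthogonal to $M_{H,p}(\ga)\otimes W$. This proves irreducibility.

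Hence $\Om^\ga_{\bullet,0}$ lies in a single summand $M_\ga\otimes F_{M_\ga}$, and $P'$ consists of these sectors $M_\ga$. For $\al\in L$ we have $M_\al\in P$. Multiplication by $e_\al$ shows that $M_{\ga+\al}$ occurs in $M_\al\bt M_\ga$, so it lies in the orbit of $M_\ga$. Finally, $\Lambda/L$ is finite by Proposition \ref{p:lattice}.
\end{proof}

\subsection{A random walk on the sectors}
The rule $\delta_X*\delta_{X'}=\sum_Np_{XX'}^N\delta_N$ defines a commutative and associative convolution of probability measures on $S$. Fix a probability measure $\mu$ with full support, and let $\mu^n$ be its $n$-th convolution power. We use the following result.

\begin{thm}[{\cite[Theorem 5.31]{LR}}]\label{t:LR}
In a rigid $C^*$-tensor category with simple unit and a unitary braiding, every object $B$ is amenable. That is, the fusion matrix $\Gamma_B=(\dim\Hom(N,B\bt M))_{N,M}$, indexed by the irreducible objects, has operator norm $d_B$ on $\ell^2$.
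\end{thm}

For a finite set $I\subset S$ and $\ep>0$, set
\[
\mathcal U(I,\ep)=\{X\in S\mid |s(X,M)-1|<\ep\text{ for all }M\in I\}.
\]

\begin{lem}\label{l:walk}
\begin{enumerate}
\item $\liminf_n\mu^n(\mathcal U(I,\ep))>0$.
\item $\|\mu^n*\delta_X-\mu^n\|_{\ell^1}\to0$ for every $X\in S$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $N\ne V$, then $|\int s(N,-)\,d\mu|<1$, by Corollary \ref{c:nondeg} and $s(N,V)=1$. So \eqref{e:char} gives
\[
\int s(N,-)\,d\mu^n=\Bigl(\int s(N,-)\,d\mu\Bigr)^n\longrightarrow\delta_{N,V}.
\]
We may assume that $I$ is non-empty. Let $B=\bigoplus_{M\in I}(M\oplus M^*)$ and
\[
\varphi(X)=\sum_{M\in I}2d_M\re s(M,X)\in[-d_B,d_B].
\]
By \eqref{e:char}, $\varphi^k=\sum_Nd_N\dim\Hom(N,B^{\bt k})\,s(N,-)$. Hence
\[
\int\varphi^k\,d\mu^n\longrightarrow\dim\Hom(V,B^{\bt k})=\ip{\Gamma_B^k\delta_V,\delta_V}.
\]
Thus the law of $\varphi$ under $\mu^n$ converges weakly to the spectral measure of the self-adjoint operator $\Gamma_B$ at $\delta_V$.

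The vector $\delta_V$ is cyclic for the operators $\Gamma_M$, which commute with $\Gamma_B$. So the support of this measure is the whole spectrum of $\Gamma_B$. Since $\Gamma_B$ has non-negative entries, its spectrum contains its norm, which is $d_B$ by Theorem \ref{t:LR}. Therefore $\liminf\mu^n\{\varphi>d_B-\ep'\}>0$ for every $\ep'>0$. For small $\ep'$, this set is contained in $\mathcal U(I,\ep)$.

(2) Write $\mu=a\nu+(1-a)\nu'$, where $\nu=(\delta_V+\delta_X)/2$, $\nu'$ is a probability measure and $0<a<1$. Then
\[
\|\nu^k*(\delta_X-\delta_V)\|_{\ell^1}\le2^{-k}\sum_j\Bigl|\binom kj-\binom k{j-1}\Bigr|\longrightarrow0 .
\]
The assertion follows from $\mu^n=\sum_k\binom nka^k(1-a)^{n-k}\,\nu^k*\nu'^{\,n-k}$.
\end{proof}

\subsection{Finiteness}

\begin{prop}\label{p:orbits}
$P$ has finitely many orbits on $S$.
\end{prop}
\begin{proof}
Suppose that $s(X_n,M)\to1$ for all $M$. Then $\kappa_{X_n}\chi_{T_{X_n}}\to\chi_F$, by Theorem \ref{t:verlinde} and dominated convergence. Since $S$ is countable, Lemma \ref{l:light} therefore gives $I$ and $\ep$ such that $T_X$ has a non-zero vector of neutral weights $(0,0)$ for every $X\in\mathcal U(I,\ep)$.

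For such an $X$, there are $N\in P$ and $M\in P'$ with $N\subset X\bt M$. By Frobenius reciprocity, $X\cong N\bt M^*$. By Lemma \ref{l:Pprime}, the set $\mathcal U(I,\ep)$ is thus contained in finitely many orbits. By Lemma \ref{l:walk}(1), one of these, say $PX_0$, satisfies $\limsup\mu^n(PX_0)>0$.

For $X\in PX_0$ we have $(\delta_X*\delta_{X_0^*})(P)\ge d_{X_0}^{-2}$. So Lemma \ref{l:walk}(2) gives $b=\limsup\mu^n(P)>0$. Pass to a subsequence along which $\mu^n(P)\to b$. For any $X\in S$ we have $(\mu^n*\delta_X)(PX)\ge\mu^n(P)$. By Lemma \ref{l:walk}(2) again, $\liminf\mu^n(PX)\ge b$ along this subsequence. Hence there are at most $1/b$ orbits.
\end{proof}

\begin{thm}\label{t:finite}
Each $\Om^\ga$ is a finite direct sum of irreducible $R\otimes\bar R$-modules. Only finitely many isomorphism classes occur in $\Om$.
\end{thm}
\begin{proof}
The charges of a sector $M$ lie in one coset of $\Lambda\cap H_l$. Hence so do the vectors $\la$ for which $M^{(\la)}$ has a vector of charge $p\ga$. If $\al\in L\cap H_l$, then $e_\al\in V$, so $V^{(\al)}\cong V$ by Lemma \ref{l:flow}. The group $L\cap H_l$ has finite index in $\Lambda\cap H_l$. Thus each orbit contains only finitely many sectors having a vector of charge $p\ga$.

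By Proposition \ref{p:orbits}, only finitely many summands $M\otimes F_M$ meet $F^\ga$. Each is irreducible over $V\otimes\bar V$ by Corollary \ref{c:irr}. Its part of charge $\ga$ is therefore irreducible over $A$, and so is the tensor product of $M_{H,p}(\ga)$ with an irreducible $R\otimes\bar R$-module. This proves the first assertion. The second follows from Lemma \ref{l:L}, since $\Lambda/L$ is finite.
\end{proof}

\section{Current-current deformation}\label{s:deform}

Parts (1) and (2) of the Main Theorem are Proposition \ref{p:lattice} and Theorem \ref{t:finite}. In this section we prove part (3) and give some consequences.

\subsection{Rational points of the deformation family}
For $p'\in P_>(H)$, let $G_{H,p'}=\bigoplus_{\al\in H}M_{H,p'}(\al)$ be the generalized full vertex algebra of \cite[Section 4.4]{M1}. By \cite[Section 6]{M1}, the subalgebra
\[
F_{p'}=\bigoplus_{\al\in\Lambda}M_{H,p'}(\al)\otimes\Om^\al\subset G_{H,p'}\otimes\Om
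\]
is a full conformal vertex algebra of central charge $(c,\bar c)$, and $F_p\cong F$. All members of this family have the same vacuum space. So each is a current-current deformation of any other.

\begin{thm}\label{t:deform}
Every $F_{p'}$ is a conformal field theory. It is rational if and only if $p'$ preserves $\Lambda\otimes\Q$, and such $p'$ are dense in $P_>(H)$.
\end{thm}
\begin{proof}
\emph{Compactness.} The group $\Lambda$ is a lattice, and $\Om^\al$ depends only on $\al+L$. So $F_{p'}$ is compact. Its subspace of weight $(0,0)$ is $\Om^0_{0,0}=\C\va$.

\emph{Unitarity.} The identities \eqref{e:adj} and \eqref{e:star} involve no powers of $-1$, so they make sense for generalized full vertex algebras. Give $G_{H,p'}$ the Fock inner product. Let $*$ send the lowest weight vector of charge $\al$ to that of charge $-\al$, and extend it by $(J(n)a)^*=(-1)^{n+1}J(n)a^*$ for $J\in H$. Both identities then follow from the explicit vertex operators of $G_{H,p'}$.

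On $F=F_p$, the inner product, the map $*$ and the vertex operator are tensor products of those of $G_{H,p}$ and $\Om$. Cancelling the first factor, we see that $\Om$ satisfies both identities. Hence so does $F_{p'}$.

\emph{Modular covariance.} The part of charge zero in the tensor product of the chiral and anti-chiral algebras of $F_{p'}$ is $M_{H,p'}\otimes R\otimes\bar R$. The other parts have vanishing traces. For $u\in M_{H,p'}$ and $r\in R\otimes\bar R$, the one-point function of $u\otimes r$ is
\begin{equation}\label{e:theta}
\sum_{\ga\in L^\vee/L}\Theta^{p'}_\ga(u;\tau)\,\psi_\ga(r;\tau).
\end{equation}
Here $\Theta^{p'}_\ga$ is the trace function of $\bigoplus_{\al\in\ga+L}M_{H,p'}(\al)$, and $\psi_\ga$ is that of $\Om^\ga$.

The series $\psi_\ga$ converges absolutely, because it is the trace function of $F^\ga$ multiplied by a monomial and by powers of the Dedekind functions $\eta$ and $\bar\eta$. So \eqref{e:theta} converges absolutely, even when its terms are separated by $H$-charge. This suffices, since $R_1$ and $\bar R_1$ are semisimple and hence the central currents of $F_{p'}$ lie in $H\otimes\C$.

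By \eqref{e:fock} and Poisson summation, the vector $(\Theta^{p'}_\ga(u;\tau))_\ga$ transforms under $\tau\mapsto-1/\tau$ with the weight of $u$ and the finite Fourier transform $\mathcal F$ of $L^\vee/L$. The matrix $\mathcal F$ is symmetric and does not depend on $p'$.

For fixed $\tau$, the vectors $(\Theta^p_\ga(u;\tau))_\ga$ span $\C^{L^\vee/L}$. Indeed, by \eqref{e:fock} with imaginary $\la$, a linear relation among their components would give a vanishing Fourier series in $\la$. Thus \eqref{e:mod} for $F$ implies that $(\psi_\ga(r;\tau))_\ga$ transforms with the weight of $r$ and the matrix $\mathcal F^{-1}$. Hence \eqref{e:theta} satisfies \eqref{e:mod} for every $p'$.

\emph{Rationality.} Write $H_l'=p'H$ and $H_r'=\ker p'$. Suppose that $p'$ preserves $\Lambda\otimes\Q$. Then $L'=(L\cap H'_l)\oplus(L\cap H'_r)$ has finite index in $\Lambda$. The chiral and anti-chiral algebras of $F_{p'}$ contain
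\[
V_{L\cap H_l'}\otimes R\qquad\text{and}\qquad\bar V_{L\cap H_r'}\otimes\bar R,
\]
where the first factors are lattice vertex operator algebras. By Theorem \ref{t:finite}, each coset of $L'$ in $\Lambda$ contributes a module of finite length over these subalgebras. So $F_{p'}$ is rational.

Conversely, the charges of an irreducible summand of $F_{p'}$ lie in one coset of $(\Lambda\cap H_l')\oplus(\Lambda\cap H_r')$. If $F_{p'}$ is rational, this subgroup has finite index in $\Lambda$, and so $p'$ preserves $\Lambda\otimes\Q$.

Finally, rational subspaces are dense in the Grassmannian. The bilinear form is rational on $\Lambda$, so the orthogonal complement of a rational subspace is rational. This proves the density.
\end{proof}

\begin{cor}\label{c:final}
Let $F$ be a quasi-rational conformal field theory.
\begin{enumerate}
\item The central charges $c,\bar c$ and all neutral weights are rational numbers.
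\item If $F_{1,0}$ or $F_{0,1}$ is semisimple or zero, then $F$ is rational.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Choose $p'$ preserving $\Lambda\otimes\Q$. The partition function of $F_{p'}$ is a finite sum of products of chiral and anti-chiral characters. It is invariant under $\tau\mapsto-1/\tau$, and invariant up to a phase under $\tau\mapsto\tau+1$. By the theorem of Anderson and Moore \cite{AM} (see also \cite[Section 11]{DLM}), the central charges and conformal weights of $F_{p'}$ are rational. The weights of its Fock modules are also rational, so the neutral weights are rational.

(2) In this case $p$ is $0$ or $1$, so it preserves $\Lambda\otimes\Q$.
\end{proof}

\subsection{Remarks on the hypotheses}

\begin{rem}
There is a converse. Suppose that (1) and (2) of the Main Theorem hold and that $R$ is $C_2$-cofinite. Then each sector is a finite sum of tensor products of irreducible modules over $V_{L\cap H_l}$, a Heisenberg algebra and $R$. All of these are $C_1$-cofinite, so $F$ is quasi-rational.
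\end{rem}

\begin{rem}
Neither modular covariance nor quasi-rationality can be omitted. Take a circle theory of \cite[Section 6.3]{M1} whose squared radius is irrational, and let $F^+$ be the subalgebra fixed by the reflection. It is compact and unitary, has no currents, and has infinitely many sectors over its chiral algebra $M(1)^+$. These sectors are all $C_1$-cofinite \cite{ALY}, but $F^+$ is not modular covariant. Adding the twisted sectors gives the usual $\Z_2$-orbifold. It is modular covariant, irrational and without currents, and its twisted sectors are not $C_1$-cofinite \cite{ALY}.
\end{rem}

\end{document}
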